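\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tN}{{}^t\!N}
\newcommand{\se}{\mathsf{e}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Continued fractions of extremal numbers]
{The continued fraction expansion of an extremal number is morphic or normal}
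\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By a theorem of Lagrange, the partial quotients of a quadratic real number
form an ultimately periodic sequence. Those of almost every real number form
instead a \emph{normal} sequence: each finite word of positive integers occurs
in it with frequency equal to the mass of the corresponding subinterval of
$(0,1)$ for the Gauss measure $dx/((1+x)\log 2)$. We study here a countable
class of numbers which turns out to split into two parts, one close to the
first behavior and the other exhibiting the second.

Put $\gamma=(1+\sqrt5)/2$. A real number $\xi$, neither rational nor quadratic,
is called \emph{extremal} if, for some $c>0$, the inequalities
\[
 |x_0|\le X,\quad |x_0\xi-x_1|\le cX^{-1/\gamma},\quad
 |x_0\xi^2-x_2|\le cX^{-1/\gamma}
\]
have a non-zero integer solution for every $X\ge1$. Davenport and Schmidt
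\cite{DS} showed that no larger exponent can occur. Roy \cite{Ra} proved that
extremal numbers exist. They are transcendental, and each of them satisfies
\begin{equation}\label{eq:measure}
 |\xi-p/q|\gg q^{-2}(1+\log q)^{-t}
\end{equation}
for some $t\ge 0$ \cite[Theorem 1.3]{Ra}.

In \cite{Rb}, Roy asked whether all extremal numbers are badly approximable.
He attached to each of them a sequence of integer matrices, and determined the
continued fraction expansion when these matrices lie in $\GL_2(\bZ)$. For an
arbitrary extremal number, he showed that the partial quotients are bounded as
soon as a certain sequence of determinants is bounded, and he asked whether the
converse holds. His later papers \cite{Rc,Rd} contain finer results on special
families of badly approximable extremal numbers.

In this paper we prove the converse, and we describe the expansion of every
extremal number. Everything is decided by one rational number $\kappa$, the
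trace of a commutator. If $\kappa$ is an integer, the partial quotients are
bounded and are generated by a substitution. Otherwise they form a normal
sequence. Both cases occur.

\section{Notation and statements of the main results}

Let $F$ be the free group on two letters $a$ and $b$, and let $\sigma$ be its
automorphism given by $\sigma(a)=ab$ and $\sigma(b)=a$. The words
$w_k=\sigma^{k-1}(b)$ satisfy $w_{k+2}=w_{k+1}w_k$ for $k\ge1$, and any two
consecutive ones generate $F$. They converge to the Fibonacci word
$f_1f_2f_3\dots=abaab\dots$, and we put $u_n=f_1\cdots f_n$. A word $w$ of
length $|w|$ has $|w|$ proper prefixes, counting the empty word.

As in \cite{Rb}, let $\cP$ be the group of non-singular $2\times2$ matrices
with relatively prime integer entries, the product $A*B$ being $AB$ divided by
the greatest common divisor of its entries. We write $\|A\|$ for the maximum
norm. A \emph{Fibonacci sequence} in $\cP$ is a sequence with
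$W_{k+2}=W_{k+1}*W_k$ for $k\ge 1$. It is \emph{admissible} if there is
$N\in\cP$ with $N\ne\pm\tN$ such that all $W_kN_k$ are symmetric, where
$N_k=N$ for even $k$ and $N_k=\tN$ for odd $k$. By \cite[Theorem 2.1]{Rb},
each extremal number $\xi$ has an \emph{associated} sequence, namely an
unbounded admissible Fibonacci sequence with
\begin{equation}\label{eq:assoc}
 \|W_{k+1}\|\asymp\|W_k\|^\gamma,\quad
 \|(\xi,-1)W_k\|\asymp\|W_k\|^{-1},\quad |\det W_k|\asymp1 .
\end{equation}
It is unique up to signs and initial terms. By the same theorem, an unbounded
admissible Fibonacci sequence is associated to some extremal number whenever
\begin{equation}\label{eq:conv}
 \|W_{k+2}\|\gg\|W_{k+1}\|\,\|W_k\|\quad\text{and}\quad|\det W_k|\ll1 .
\end{equation}

Fix $\xi$ and $(W_k)$ as in \eqref{eq:assoc}. Let $\Phi\colon F\to\cP$ be the
morphism with $\Phi(w_k)=W_k$, let $\Gamma$ be its image, and put
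$\Phi_k=\Phi\circ\sigma^{k-1}$. Computing in $\GL_2(\bQ)$, we define
\[
 \kappa=\tr(W_2^{-1}W_1^{-1}W_2W_1)=2-\frac{(N_{12}-N_{21})^2}{\det N}.
\]
The second expression comes from the identity $W_2W_1\tN=W_1W_2N$ (see the
proof of \cite[Lemma 4.4]{Rb}). Since $\sigma$ maps $\chi=a^{-1}b^{-1}ab$ to
$\chi^{-1}$, the number $\kappa$ depends only on $\xi$. It is constant on the
$\GL_2(\bQ)$-orbit of $\xi$, because this action conjugates the associated
sequence. Our main result is the following.

\begin{theorem}\label{thm:main}
For any extremal number $\xi$, the following conditions are equivalent:
\begin{itemize}
\item[(i)] $\xi$ is badly approximable;
\item[(ii)] the sequence $(\det\Phi(u_n))_{n\ge1}$ is bounded;
\item[(iii)] the determinant is bounded on $\Gamma$;
\item[(iv)] $\kappa\in\bZ$, that is, $\det N$ divides $(N_{12}-N_{21})^2$.
\end{itemize}
If they hold, the sequence of partial quotients of $\xi$ is morphic. If they
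fail, it is normal.
\end{theorem}

Here \emph{morphic} means that, up to its first terms, the sequence is the
image under a morphism of a fixed point of a substitution on a finite
alphabet. The implication (ii)$\Rightarrow$(i) is Theorem 2.3 of \cite{Rb},
and (iii)$\Rightarrow$(ii) is trivial. So Theorem \ref{thm:main} follows from
the next three statements.

\begin{theorem}\label{thm:A}
The determinant is bounded on $\Gamma$ if and only if $\kappa\in\bZ$.
\end{theorem}

\begin{theorem}\label{thm:B}
Suppose that the determinant is bounded on $\Gamma$. Then there exist a finite
set $J$ with a right action of $F$, an element $j_0\in J$, and non-empty words
of positive integers $\omega(j,\se)$, for $j\in J$ and $\se\in\{a,b\}$, such
that the sequence of partial quotients of $\xi$ agrees, up to initial terms,
with
\[
 \omega(j_0,f_1)\,\omega(j_0u_1,f_2)\,\omega(j_0u_2,f_3)\cdots .
\]
This sequence is morphic.
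\end{theorem}

When $J$ has one element, these are the expansions of
\cite[Theorem 2.2]{Rb}. For the other case, let
$X\simeq\SL_2(\bR)/\SL_2(\bZ)$ be the space of lattices of $\bR^2$ up to
homothety, let $o\in X$ be the class of $\bZ^2$, and put
\[
 D_t=\mat{e^{-t}}00{e^t},\qquad L_y=\mat10{-y}1 .
\]

\begin{theorem}\label{thm:C}
Suppose that the determinant is unbounded on $\Gamma$. Then the trajectory
$(D_tL_\xi o)_{t\ge0}$ is equidistributed in $X$ for the Haar measure, and the
sequence of partial quotients of $\xi$ is normal.
\end{theorem}

The proof rests on the measure classification of Lindenstrauss \cite{Li}.
Measure rigidity was applied to the continued fractions of typical points of
fractals by Einsiedler, Fishman and Shapira \cite{EFS} and by Simmons and Weiss
\cite{SW}. Here the number is fixed. The randomness comes from the choice of a
prefix of the Fibonacci word, which produces a non-stationary random walk on a
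product of trees.

The numbers constructed in \cite[\S6]{Rb} have $\kappa=m+2$, where $m$ is any
non-zero integer. Our last result shows that Theorem \ref{thm:C} is not
vacuous either.

\begin{theorem}\label{thm:D}
There are infinitely many $\GL_2(\bQ)$-orbits of extremal numbers for which
$\kappa$ has denominator $4$. All their elements have a normal continued
fraction expansion.
\end{theorem}

\section{Proof of Theorem \ref{thm:A}}

We let matrices act on slopes: $A\cdot y$ is defined by requiring that
$A\binom1y$ be proportional to $\binom1{A\cdot y}$. The first lemma is
implicit in \cite[\S5]{Rb}.

\begin{lemma}\label{lem:rank1}
There are transcendental real numbers $\eta_k\ne\xi$, depending only on the
parity of $k$, and real numbers $\lambda_k$ such that
\[
 W_k=\lambda_k\binom1\xi(-\eta_k,\ 1)+O(\|W_k\|^{-1}).
\]
\end{lemma}

\begin{proof}
Since $W_kN_k$ is symmetric, \eqref{eq:assoc} shows that it differs by
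$O(\|W_k\|^{-1})$ from a multiple of $\binom1\xi(1,\xi)$. Define $\eta_k$ so
that $(-\eta_k,1)$ is proportional to $(1,\xi)N_k^{-1}$. It is transcendental
because $\xi$ is. As $N$ is not skew-symmetric, we have
$(1,\xi)N_k^{-1}\binom1\xi\ne0$, and so $\eta_k\ne\xi$.
\end{proof}

\begin{lemma}\label{lem:irred}
No subgroup of finite index of $\Gamma$ has a common eigenvector over an
extension of $\bQ$.
\end{lemma}

\begin{proof}
For large $k$, Lemma \ref{lem:rank1} shows that the eigenvalues of $W_k$ have
distinct absolute values, so that all its positive powers have the same two
eigenlines. An eigenline common to a subgroup of finite index is thus an
eigenline of each such $W_k$. It is defined over a number field, which we
embed in $\mathbb C$. In the limit, it is an eigenline of
$\binom1\xi(-\eta_1,1)$. This is impossible, since the eigenlines of that
matrix have the transcendental slopes $\xi$ and $\eta_1$.
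\end{proof}

Let $\widehat\Phi$ be the morphism from $F$ to $\SL_2(\overline{\bQ})$ which
maps $w_k$ to $W_k/\sqrt{\det W_k}$ for $k=1,2$. Put $\hW_k=\widehat\Phi(w_k)$
and $\tau_k=\tr\hW_k$. The Cayley--Hamilton theorem and Fricke's identity give
\begin{equation}\label{eq:trace}
 \tau_k+\tau_{k+3}=\tau_{k+1}\tau_{k+2},\qquad
 \tau_k^2+\tau_{k+1}^2+\tau_{k+2}^2-\tau_k\tau_{k+1}\tau_{k+2}=\kappa+2 .
\end{equation}
The first relation is the trace map of \cite{KKT}, and the second was applied
to extremal numbers in \cite[\S3]{Rc}. We also use Fricke's theorem that the
trace of a word in $A,B\in\SL_2$ is a polynomial with integer coefficients in
$\tr A$, $\tr B$ and $\tr AB$ (see \cite{Ho}).

Let $S$ be the set of prime factors of $\det(W_1)\det(W_2)$. Only these primes
divide the determinants of elements of $\Gamma$. So Theorem \ref{thm:A} reduces
to the following local statement.

\begin{proposition}\label{prop:local}
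Let $p$ be a prime. The $p$-adic valuation of the determinant is bounded on
$\Gamma$ if and only if $|\kappa|_p\le1$.
\end{proposition}

\begin{proof}
Embed $\overline{\bQ}$ in $\overline{\bQ}_p$. For each $w\in F$, the $p$-adic
maximum norm of $\widehat\Phi(w)$ is $|\det\Phi(w)|_p^{-1/2}$. So we must decide
when $\widehat\Phi(F)$ is $p$-adically bounded. If $|\kappa|_p>1$, the powers
of $\widehat\Phi(\chi)$ are unbounded.

Assume that $|\kappa|_p\le1$. By \eqref{eq:assoc}, the sequence $|\tau_k|_p$ is
bounded. Call an index $k$ \emph{polar} if $|\tau_k|_p>1$. In that case
$|\tau_k|_p\ge\sqrt p$, because $\tau_k^2\in\bQ$. Suppose that $k+1$ and $k+2$
are polar. If we had $|\tau_k|_p<|\tau_{k+1}\tau_{k+2}|_p$, induction would
give $|\tau_{j+3}|_p=|\tau_{j+1}\tau_{j+2}|_p$ for all $j\ge k$, against
boundedness. So $|\tau_k|_p\ge\sqrt p\,|\tau_{k+1}|_p$. Then $k$ and $k+1$ are
polar, and repeating the argument yields $|\tau_1|_p\ge p^{k/2}$. Hence,
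beyond some point, no two consecutive indices are polar. By the second relation
in \eqref{eq:trace}, three consecutive indices cannot include exactly one polar
index. Therefore $|\tau_k|_p\le1$ for all large $k$.

Since $w_k$ and $w_{k+1}$ generate $F$, all elements of $\widehat\Phi(F)$ then
have integral trace. By Lemma \ref{lem:irred} and Burnside's theorem, this
group contains a basis $B_1,\dots,B_4$ of the matrix algebra. The linear
isomorphism $A\mapsto(\tr AB_i)_{1\le i\le4}$ maps the group into a bounded
set, so the group is bounded.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}

Let $J$ be the set of cosets $\GL_2(\bZ)A$ in $\cP$ with $A\in\Gamma$, and let
$j_0=\GL_2(\bZ)$. This set is finite because the determinants are bounded, and
$\Gamma$ acts on it on the right. Each coset $j$ contains a matrix $A_j$ with
\[
 0<A_j\cdot\xi<1,\qquad A_j\cdot\eta_1<-1,\qquad A_j\cdot\eta_2<-1 .
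\]
Indeed, if $x$ is irrational with convergents $p_n/q_n$, the map
$y\mapsto-(q_ny-p_n)/(q_{n-1}y-p_{n-1})$ sends $x$ into $(0,1)$, and it sends
any given $y\ne x$ into $(-\infty,-1)$ when $n$ is large.

For $j\in J$ and $j'=jW_k$, the matrix $M_{j,k}=A_j*W_k*A_{j'}^{-1}$ lies in
$\GL_2(\bZ)$. By Lemma \ref{lem:rank1}, it is proportional to
\[
 \binom1{A_j\cdot\xi}(-A_{j'}\cdot\eta_k,\ 1)+o(1)\qquad(k\to\infty).
\]
So, for large $k$, one of $\pm M_{j,k}$ has positive entries which decrease
along rows and columns. By \cite[Corollary 4.2]{Rb}, such an element of
$\GL_2(\bZ)$ is a product $\smat{n_1}110\cdots\smat{n_l}110$ for a non-empty
word of positive integers $n_1\dots n_l$. Fix a large $k$, let $\omega(j,b)$
and $\omega(j,a)$ be the words given by $M_{j,k}$ and $M_{j,k+1}$, and let $F$
act on $J$ through $\Phi_k$.

The word $\omega(j_0,f_1)\cdots\omega(j_0u_{n-1},f_n)$ then corresponds to the
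matrix $\pm A_{j_0}*\Phi_k(u_n)*A_{j_0u_n}^{-1}$. When $u_n$ runs through the
words $w_m$, the slopes of its columns tend to $A_{j_0}\cdot\xi$. So the
infinite word in the theorem is the sequence of partial quotients of
$A_{j_0}\cdot\xi\in(0,1)$. Since $A_{j_0}\in\GL_2(\bZ)$, Serret's theorem gives
the first assertion.

The automorphism $\sigma$ permutes the finitely many actions of $F$ on $J$.
Hence there is $m\ge2$ with $j\sigma^m(w)=jw$ for all $j\in J$ and $w\in F$.
Writing $\sigma^m(\se)=\se_1\cdots\se_l$, define a substitution on
$J\times\{a,b\}$ by
\[
 (j,\se)\longmapsto(j,\se_1)(j\se_1,\se_2)\cdots(j\se_1\cdots\se_{l-1},\se_l).
\]
It fixes the word $(j_0,f_1)(j_0u_1,f_2)\cdots$, whose image under $\omega$ is
our sequence. \qed

\section{Proof of Theorem \ref{thm:C}}

For $p\in S$, let $T_p$ be the set of vertices of the Bruhat--Tits tree of
$\mathrm{PGL}_2(\bQ_p)$ (see \cite[Chapter II]{Se}), with edges of length
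$\log p$. We equip $T=\prod_{p\in S}T_p$ with the sum $d$ of the distances. We
identify $T$ with the set of classes in $X$ of the sublattices of $\bZ^2$ whose
index has all its prime factors in $S$. The components of $o$ are also denoted
$o$. We have $d(o,Ao)=\log|\det A|$ for $A\in\Gamma$. Thus the orbit $\Gamma o$
is infinite, while \eqref{eq:assoc} gives
\begin{equation}\label{eq:bounded}
 d(o,\Phi_k(w)o)=O_w(1)\qquad(w\in F,\ k\ge1).
\end{equation}
In this section, implied constants never depend on $k$.

A \emph{peak} on $T_p$ is a real function which changes by $\pm\log p$ along
each edge, and for which each vertex has at most one neighbor with a larger
value. A peak on $T$ is a sum of peaks on the factors. An example is
$v\mapsto h-d(v,z)$, for $h\in\bR$ and $z\in T$. A \emph{height} is a function
$H=\sum_i\max\{0,\beta_i\}$, where the $\beta_i$ are peaks on $T$ such that the
sets $\{\beta_i>0\}$ are pairwise disjoint. If $H$ is a height, so is
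$H\circ A$ for $A\in\Gamma$. We first show that any height is rarely large at
the points $\Phi_k(u_n)^{-1}o$.

\begin{lemma}\label{lem:index}
Let $n\ge1$, and let $k$ be large in terms of $n$. If $Q$ is a set of more than
$|w_k|/n$ proper prefixes of $w_k$, then the elements $uu'^{-1}$ with
$u,u'\in Q$ generate a subgroup of index at most $n$ in $F$.
\end{lemma}

\begin{proof}
Otherwise $Q$ lies in a right coset of a subgroup of index $>n$, and thus in a
left coset of a conjugate $G$ of this subgroup. Let $\pi_j\in\ell^2(F/G)$ be
the distribution of $uG$, where $u$ is a uniformly chosen proper prefix of
$w_j$. Then
\begin{equation}\label{eq:pi}
 \pi_{j+2}=\alpha_j\pi_{j+1}+(1-\alpha_j)\,w_{j+1}\pi_j,\qquad
 \alpha_j=\frac{|w_{j+1}|}{|w_{j+2}|}\in\Big[\frac12,\frac23\Big].
\end{equation}
Put $\epsilon_j=\|\pi_{j+1}-w_{j+1}\pi_j\|_2$. We get
\[
 \|\pi_{j+2}\|_2^2=\alpha_j\|\pi_{j+1}\|_2^2+(1-\alpha_j)\|\pi_j\|_2^2
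 -\alpha_j(1-\alpha_j)\epsilon_j^2 .
\]
So $m_j=\max\{\|\pi_j\|_2^2,\|\pi_{j+1}\|_2^2\}$ satisfies
$m_{j+2}\le m_j-\epsilon_j^2/9$, and $\sum\epsilon_j^2\le18$. Hence there is
$j\le k-3$ with $\epsilon_j,\epsilon_{j+1},\epsilon_{j+2}\le\epsilon$, where
$\epsilon=O(k^{-1/2})$ with an absolute constant.

By \eqref{eq:pi}, both $\pi_{j+1}$ and $\pi_{j+3}$ are within $\epsilon$ of
$\pi_{j+2}$. So $w_{j+2}$ and $w_{j+3}$ move $\pi_{j+2}$ by at most
$2\epsilon$. These two words generate $F$. From any point of $F/G$, they and
their inverses thus reach at least $n+1$ points in at most $n$ steps. It
follows that $\pi_{j+2}$ and $\pi_{j+3}$ are everywhere at most
$1/(n+1)+(2n+1)\epsilon$. By \eqref{eq:pi}, the same holds for $\pi_k$. For
large $k$ this bound is less than $1/n$, a contradiction.
\end{proof}

Fix $r\ge6$ such that Lemma \ref{lem:index} applies with $n=63$ to
$\sigma^r(b)=w_{r+1}$ and to $\sigma^r(a)=w_{r+2}$. Let $F^2$ be the subgroup
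of $F$ generated by the squares. For each letter $\se$, we sort the proper
prefixes $u$ of $\sigma^r(\se)$ into eight \emph{classes}, according to the
letter which follows $u$ and to the image of $u$ in
$F/F^2\simeq(\bZ/2\bZ)^2$. All eight possibilities occur in
$w_7=abaababaabaab$, and $\sigma^r(\se)$ is a product of copies of $w_7$ and of
$w_8=w_7w_6$. So each class has at least $|\sigma^r(\se)|/21$ elements.

The next lemma is a contraction inequality of the kind used by Eskin and
Margulis \cite{EM}. We do not know that our walk expands uniformly. We
therefore compare two starting points, instead of two successive times.

\begin{lemma}\label{lem:step}
There exist $s,\ell>0$, $\theta\in(0,1)$ and finite sets $K_k\subset T$
containing $o$ $(k\ge1)$ with the following property. Let
$y=\Phi_{k+r}(x)^{-1}z'$, where $z'\in K_{k+r}$ and $x$ is a prefix of
$w_{r+2}$. If $y\notin K_k$, there is $z\in K_k$ with $d(y,z)\le\ell$ such
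that, for each height $H$ and each class $P$,
\[
 \bE\,e^{sH(gy)}\le\theta\,\bE\,e^{sH(gz)}+2,
\]
where $g=\Phi_k(u)^{-1}$ and $u$ is uniformly distributed in $P$.
\end{lemma}

\begin{proof}
Let $F_0$ be the intersection of all subgroups of $F$ of index at most $63$.
It is a characteristic subgroup of finite index, and we fix a finite generating
set $\mathcal G$ for it. By Lemma \ref{lem:index}, there is a constant $c_1$
such that, whenever $Q$ consists of more than one third of a class, each
element of $\mathcal G$ is a product of at most $c_1$ elements $uu'^{-1}$ with
$u,u'\in Q$. By \eqref{eq:bounded}, there is $c_2$ with
$d(o,\Phi_k(u)o)\le c_2$ for all $k$ and all prefixes $u$ of $w_{r+2}$.

We define $K_k=\prod_p K_{k,p}$ and $z$ one factor at a time. If
$|\kappa|_p\le1$, let $K_{k,p}$ be the orbit $\Gamma o\subset T_p$. It is
finite by Proposition \ref{prop:local} and contains the component $y_p$. We
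take $z_p=y_p$.

Now let $|\kappa|_p>1$, and work in $T_p$, dropping the index $p$ from points.
Put
\[
 \rho_k(v)=\max_{w\in\mathcal G}d(v,\Phi_k(w)v),\qquad
 K_{k,p}=\{v\,;\,\rho_k(v)\le2c_1c_2\}.
\]
The function $\rho_k$ is convex along geodesics, so $K_{k,p}$ is a subtree. It
contains $o$. It is finite, for otherwise it would contain a ray, whose end in
$\mathbb P^1(\bQ_p)$ would be fixed by $\Phi_k(F_0)$, against Lemma
\ref{lem:irred}. Let $z$ be the point of $K_{k,p}$ closest to $y$. It lies on
the geodesic $[o,y]$. We prove three claims.

\smallskip
(a) \emph{We have $d(y,z)=O(1)$.}
For $w\in\mathcal G$, the word $w'=x\sigma^{-r}(w)x^{-1}$ belongs to a fixed
finite subset of $F_0$. So
$d(y,\Phi_k(w)y)=d(z',\Phi_{k+r}(w')z')=O(1)$, that is $\rho_k(y)=O(1)$. By
convexity, $\rho_k$ decreases by at least $\log p$ along each edge from $y$ to
$z$. Hence $d(y,z)\le\rho_k(y)$.

\smallskip
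(b) \emph{The points $\Phi_k(u)^{-1}z$ with $u\in P$ are within $O(1)$ of each
other.}
As $|\kappa|_p>1$, the element $\Phi_k(\chi)=\Phi(\chi)^{\pm1}$ is a
translation along an axis which does not depend on $k$. Put $n=[F:F_0]$. For
$w\in F$ we have $w^{-1}\chi^nw\in F_0$, so $\Phi_k(\chi)^n$ moves
$\Phi_k(w)z$ by $O_w(1)$. This point is therefore within $O_w(1)$ of the axis.
By \eqref{eq:bounded}, its distance from $o$ is $d(o,z)+O_w(1)$. So two of the
three points $z$, $\Phi_k(w)z$, $\Phi_k(w^2)z$ are within $O_w(1)$ of each
other. In each case we get $d(z,\Phi_k(w^2)z)=O_w(1)$. The claim follows since
the finitely many elements $uu'^{-1}$ with $u,u'\in P$ are products of squares.

\smallskip
(c) \emph{For each peak $\beta$ on $T_p$, we have
$\bE\,\beta(gy)\le\bE\,\beta(gz)-d(y,z)/3$.}
Let $(v,v')$ be an edge of $[z,y]$, with $v'$ on the side of $y$. Let $Q$ be
the set of $u\in P$ for which $\beta(gv')>\beta(gv)$. It suffices to show that
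$|Q|\le|P|/3$. Let $\phi$ map each vertex to its neighbor with a larger value
of $\beta$, or to itself if there is none. This map does not increase
distances. Along a geodesic, $\beta$ cannot decrease and then increase. So, for
$u\in Q$, it increases all along $[go,gv']$, and $gv'=\phi^m(go)$, where $m$ is
the number of edges of $[o,v']$. For $u,u'\in Q$, with corresponding elements
$g,g'$, we obtain
\[
 d(v',\Phi_k(uu'^{-1})v')=d(gv',g'v')\le d(go,g'o)\le2c_2 .
\]
If $|Q|>|P|/3$, this gives $\rho_k(v')\le2c_1c_2$, whereas
$v'\notin K_{k,p}$.

\smallskip
We return to $T$. By (a) and (b), all points $gy$ and $gz$ lie in a set of
diameter at most some constant $\ell\ge1$. Put $s=1/(10\ell^2)$ and
$\theta=1-s/10$. If $H\le\ell$ at all these points, then
$\bE\,e^{sH(gy)}\le2$. Otherwise, since peaks are $1$-Lipschitz, $H$ agrees at
all of them with a single peak $\beta$. Put $\beta_0=\bE\,\beta(gz)$. Using (c),
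the bound $d(y,z)\ge\log2$, and $e^t\le1+t+t^2$ for $|t|\le1$, we find
\[
 \bE\,e^{sH(gy)}\le e^{s\beta_0}\Big(1-\frac{s\log2}3+s^2\ell^2\Big)
 \le\theta e^{s\beta_0}\le\theta\,\bE\,e^{sH(gz)}.\qedhere
\]
\end{proof}

For $Z\subset T$, let $\delta(Z)$ be the supremum, over $k\ge1$, of the upper
density of the set of integers $n\ge0$ with $\Phi_k(u_n)^{-1}o\in Z$.

\begin{proposition}\label{prop:tail}
There is a constant $c_3$ such that, for each $h>0$:
\begin{itemize}
\item[(i)] $\delta(\{H\ge h\})\le c_3e^{-sh}$ for every height $H$;
\item[(ii)] $\delta(Z)\le c_3ne^{-sh}$ if each closed ball of radius $2h$
centered in $Z$ contains at most $n$ points of $Z$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $k$ and $H$, and let $m\ge2$. As in \cite{DT}, the proper prefixes $u$ of
$\sigma^{mr}(a)$ correspond bijectively to the sequences
$(x_j,\se_j)_{0\le j<m}$ in which $\se_j$ is a letter and $x_j\se_j$ is a prefix
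of $\sigma^r(\se_{j+1})$, with $\se_m=a$. The correspondence is
$u=\sigma^{(m-1)r}(x_{m-1})\cdots\sigma^r(x_1)x_0$. Thus
\[
 \Phi_k(u)^{-1}=g_0g_1\cdots g_{m-1},\qquad g_j=\Phi_{k+jr}(x_j)^{-1}.
\]
Choose $u$ uniformly, and condition on all letters $\se_j$ and on the images
of all $x_j$ in $F/F^2$. The $x_j$ are then independent, and each is uniformly
distributed in a class.

We define $z_j\in K_{k+jr}$ by descending induction, starting with
$z_{m-1}=o$. Given $z_j$ with $j\ge1$, put $y_j=g_jz_j$. If
$y_j\in K_{k+(j-1)r}$, take $z_{j-1}=y_j$. Otherwise take for $z_{j-1}$ the
point given by Lemma \ref{lem:step}, and call this step a \emph{correction}.
Note that $z_j$ depends only on the $x_i$ with $i>j$. Let $\nu$ be the number
of corrections, put $B=2/(1-\theta)$, and for fixed $v\in T$ set
\[
 \psi_j(v)=\bE\,e^{sH(g_0\cdots g_jv)}-B .
\]
Then $\psi_j(z_j)$ is the average of $\psi_{j-1}(y_j)$ over $x_j$. At a
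correction, we apply Lemma \ref{lem:step} to the heights
$H\circ(g_0\cdots g_{j-2})$ and average. This gives
$\psi_{j-1}(y_j)\le\theta\psi_{j-1}(z_{j-1})$. Consequently
\[
 \psi_{m-1}(o)\le\bE\big(\theta^\nu\psi_0(z_0)\big)\le c\,\bE\,\theta^\nu ,
\]
where $c$ depends only on $k$ and $H$, because $K_k$ is finite. Removing the
conditioning, we get
\[
 \bE\exp\big(sH(\Phi_k(u)^{-1}o)\big)\le B+c\,\bE\,\theta^\nu .
\]

We have $d(\Phi_k(u)^{-1}o,g_0z_0)\le\ell\nu$. So a bound on $\nu$ confines
$\Phi_k(u)^{-1}o$ to a finite set independent of $m$. As $\Gamma o$ is
infinite, Lemma \ref{lem:index} shows that $\Phi_k(u)^{-1}o$ takes any given
value with probability tending to $0$ as $m\to\infty$. Therefore
$\bE\,\theta^\nu\to0$. Since $|\sigma^{(m+1)r}(a)|\le2^r|\sigma^{mr}(a)|$,
Markov's inequality yields (i) with $c_3=2^rB$.

In (ii), a greedy coloring splits $Z$ into $n$ sets $Z'$ whose points are more
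than $2h$ apart. We apply (i) to the heights
$\sum_{z\in Z'}\max\{0,h-d(\cdot,z)\}$.
\end{proof}

We now relate these estimates to the trajectory $x(t)=D_tL_\xi o$.

\begin{lemma}\label{lem:shadow}
Let $Y\subset X$ be open, and let $V$ be a neighborhood of the identity in
$\SL_2(\bR)$. The set of $t\ge0$ with $x(t)\in Y$ has upper density at most
$4\delta^*$, where
\[
 \delta^*=\sup_{g\in\GL_2(\bR)}\delta(\{v\in T\,;\,gv\in VY\}).
\]
\end{lemma}

\begin{proof}
Let $I$ be a compact interval centered at $\xi$ which avoids $\eta_1$ and
$\eta_2$. By Lemma \ref{lem:rank1}, for large $j$ and $y\in I$, the first
coordinate of $W_j\binom1y$ has absolute value $\asymp\|W_j\|$. Moreover $W_j$
maps $I$ into itself with derivative $O(\|W_j\|^{-2})$, and
$W_j\cdot\xi\to\xi$.

Take $k$ large, and put $B_n=\Phi_k(f_n)\in\{W_k,W_{k+1}\}$,
$\xi_n=\Phi_k(u_n)^{-1}\cdot\xi$ and $v_n=\Phi_k(u_n)^{-1}o$. Since $\xi_n$ is
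a limit of points $B_{n+1}\cdots B_m\cdot\xi$, it lies in
$B_{n+1}B_{n+2}\cdot I$. The word $bb$ does not occur in the Fibonacci word.
Each of $w_{k+1}w_{k+1}$, $w_{k+1}w_k$ and
$w_kw_{k+1}=w_{k+1}w_{k-2}w_{k-1}$ consists of $w_{k+1}w_{k-2}$ followed by
words $w_j$ with $j\ge k-3$. So all $\xi_n$, including $\xi_0=\xi$, belong to
$W_{k+1}W_{k-2}\cdot I$, and
\begin{equation}\label{eq:close}
 |\xi_n-\xi|\ll\|W_{k+1}\|^{-2}\|W_{k-2}\|^{-2}.
\end{equation}

The matrix $|\det B_n|^{-1/2}L_{\xi_{n-1}}B_nL_{\xi_n}^{-1}$ is upper
triangular. Its diagonal is $(\pm e^{l_n},\pm e^{-l_n})$ with
$l_n=\log\|B_n\|+O(1)$, and its remaining entry is $O(e^{l_n})$. Put
$t_n=l_1+\dots+l_n$. Multiplying these matrices and summing a geometric
series, we see that $D_{t_n}L_\xi\Phi_k(u_n)$ is proportional to
$\smat1{b_n}01E_nL_{\xi_n}$, with $b_n=O(1)$ and $E_n=\smat100{\pm1}$. Hence
\[
 x(t_n+t)=\mat1{e^{-2t}b_n}01L_{\pm e^{2t}(\xi_n-\xi)}\,E_nD_tL_\xi v_n .
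\]
By \eqref{eq:close}, there is $t^*$, independent of $k$, such that for large
$k$ and $t^*\le t\le l_{n+1}$, the condition $x(t_n+t)\in Y$ implies
$E_nD_tL_\xi v_n\in VY$. For fixed $t$, the latter holds for a set of integers
$n$ of upper density at most $2\delta^*$. Put $l=\inf l_n$. For large $k$, all
$l_n$ lie in $[l,2l]$ because $\gamma<2$. Integrating over $t\in[0,2l]$ and
using Fatou's lemma, we bound the required density by $t^*/l+4\delta^*$. It
remains to let $k\to\infty$.
\end{proof}

For $g\in\GL_2(\bR)$ and $v,v'\in T$, we say that $gv$ and $gv'$ are at
\emph{Hecke distance} $d(v,v')$. This is the logarithm of the least index of a
sublattice of one which is homothetic to the other. Let $V_\epsilon$ be the set
of matrices in $\SL_2(\bR)$ whose diagonal entries have absolute value $<2$ and
whose other entries have absolute value $<\epsilon$. We use three known
results. In the first two, $\mu$ is a probability measure on $X$ invariant under
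$(D_t)_{t\in\bR}$.

\begin{itemize}
\item[(A)] Suppose that almost every ergodic component of $\mu$ has positive
entropy. Suppose also that $\mu$ is \emph{recurrent}: for each Borel set $B$ and
almost every $x\in B$, there are points of $B$ at arbitrarily large finite Hecke
distance from $x$. Then $\mu$ is the Haar measure. This is
\cite[Theorem 1.1]{Li} for the group
$\SL_2(\bR)\times\prod_{p\in S}\mathrm{PGL}_2(\bQ_p)$.
\item[(B)] If $\mu(V_\epsilon x)\ll\epsilon^\alpha$ for some $\alpha>0$,
uniformly for $x$ in each compact set, then almost every ergodic component of
$\mu$ has positive entropy. This is the entropy criterion used in \cite{BL}.
\item[(C)] If $(D_tL_\xi o)_{t\ge0}$ is equidistributed, then the partial
quotients of $\xi$ form a normal sequence \cite[\S13]{SW}.
\end{itemize}

\begin{proof}[\bf Proof of Theorem \ref{thm:C}]
Let $\mu$ be a vague limit of the time averages of the trajectory $x(t)$ over
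intervals $[0,\tau]$ with $\tau\to\infty$. It is invariant under $(D_t)$. By
(A), (B) and (C), it suffices to check the following three properties.

\smallskip
\emph{No mass escapes.}
For a lattice $x$ with shortest Euclidean length $\lambda(x)$, put
$\mathrm{ht}(x)=\max\{0,\log(\mathrm{covol}(x)/\lambda(x)^2)\}$. Fix
$g\in\GL_2(\bR)$. To each line of $\bQ^2$, attach the function
$\Lambda\mapsto\log(\mathrm{covol}(g\Lambda)/|gz|^2)$ on $T$, where $z$
generates the intersection of $\Lambda$ with the line. It is a constant plus a
sum of local terms. It is a peak because exactly one sublattice of index $p$ of
$\Lambda$ contains $z$. By Hadamard's inequality, no two of these peaks are
positive at the same point. So $v\mapsto\mathrm{ht}(gv)$ is a height. By
Proposition \ref{prop:tail}(i) and Lemma \ref{lem:shadow}, the set of $t$ with
$\mathrm{ht}(x(t))>h+1$ has upper density at most $4c_3e^{-sh}$. By Mahler's
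compactness criterion, $\mu$ is thus a probability measure.

\smallskip
\emph{The measure $\mu$ is recurrent.}
Otherwise there exist $R>0$ and a compact set $Y_0$ with $\mu(Y_0)>0$ which
contains no two points at finite Hecke distance $>R$. Let $h>R$. The pairs of
points with Hecke distance in $(R,2h]$ form a closed subset of $X^2$. So we can
choose an open set $Y\supset Y_0$ and a neighborhood $V$ such that $VY$ contains
no such pair. Let $n$ be the cardinality of a ball of radius $R$ in $T$.
Proposition \ref{prop:tail}(ii) and Lemma \ref{lem:shadow} give
$\mu(Y_0)\le4c_3ne^{-sh}$. For large $h$ this is a contradiction.

\smallskip
\emph{We have $\mu(V_\epsilon x)\ll\epsilon^{s/5}$ on compact sets.}
We follow the counting method of \cite{BL}. Let $x$ lie in a compact set, on
which the constants may depend, and let $\epsilon$ be small. Fix
$x'=g_0o\in V_\epsilon^2x$, with $g_0\in\SL_2(\bR)$ bounded. We count the points
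$x''\in V_\epsilon^2x$ at Hecke distance $\log n\le\frac12\log(1/\epsilon)$
from $x'$. We have $x''=Ax'$, where $A\in\SL_2(\bR)$ is bounded and has
off-diagonal entries $O(\epsilon)$. Then $M=\sqrt n\,g_0^{-1}Ag_0$ is an integer
matrix of determinant $n$, and it determines $x''$.

Any two such matrices commute, because $MM'-M'M=O(\epsilon^{1/2})$ is
integral. If one of them, $M_0$, is not scalar, then the traceless part of
$g_0M_0g_0^{-1}$ has norm $\gg1$ and off-diagonal entries $O(\epsilon^{3/4})$.
So $M_0$ has distinct real eigenvalues. Thus all the $M$ are integral elements
of one algebra, isomorphic to $\bQ$, to $\bQ\times\bQ$ or to a real quadratic
field. For a given $n$, both eigenvalues of $M$ have absolute value
$\asymp\sqrt n$. The number of such elements is at most a constant times the
number of divisors of $n$. Indeed, in a real quadratic field the latter number
bounds the number of ideals of norm $n$, and the fundamental unit is at least
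$\gamma$.

As the prime factors of $n$ lie in $S$, there are $O(|\log\epsilon|^{2|S|})$
points $x''$ in all. Proposition \ref{prop:tail}(ii) with
$h=\frac14\log(1/\epsilon)$ and Lemma \ref{lem:shadow} then give
$\mu(V_\epsilon x)\ll|\log\epsilon|^{2|S|}\epsilon^{s/4}$.
\end{proof}

\section{Proof of Theorem \ref{thm:D}}

In this section, $|\ |$ denotes the $2$-adic absolute value. Given matrices
$A_1,A_2$ of determinant $3$, put $\hW_i=A_i/\sqrt3$ for $i=1,2$ and
$\hW_{i+2}=\hW_{i+1}\hW_i$. Write $\tr\hW_i=x_i$ if $3\mid i$, and
$\tr\hW_i=\sqrt3\,x_i$ otherwise. We call
$(x_1,x_2,x_3)=\frac13(\tr A_1,\tr A_2,\tr A_2A_1)$ the \emph{triple} of
$(A_1,A_2)$. The first relation in \eqref{eq:trace} becomes
\begin{equation}\label{eq:rec}
 x_i+x_{i+3}=\begin{cases}3x_{i+1}x_{i+2}&\text{if $3\mid i$,}\\
 x_{i+1}x_{i+2}&\text{otherwise.}\end{cases}
\end{equation}
Moreover $\kappa+2=\Delta(x_1,x_2,x_3)$, where
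$\Delta(x,y,z)=3x^2+3y^2+z^2-3xyz$. Each step of \eqref{eq:rec} preserves the
value of $\Delta$ on three consecutive terms, the term of index divisible by
$3$ being taken as $z$. The map
$G\colon(x_1,x_2,x_3)\mapsto(x_{16},x_{17},x_{18})$ is polynomial, has Jacobian
determinant $\pm1$, and preserves $\Delta$.

\begin{lemma}\label{lem:island}
The map $G$ has a fixed point $\ux\in\bQ_2^3$ with $|x_1|=2$, $|x_2|=1$ and
$|\Delta(\ux)|=4$, which has arbitrarily small compact open neighborhoods
$\Omega$ such that $G(\Omega)\subset\Omega$.
\end{lemma}

\begin{proof}
We construct a curve of fixed points, and then take a critical point of
$\Delta$ on it. Let $R$ be the ring of power series in $\alpha$ over $\bZ_2$
whose coefficients tend to $0$. Congruences are taken in $R$. For
$\beta,\zeta\in R$, put
\[
 x_2=1+4\alpha,\qquad 2x_3=1+4\zeta,\qquad x_4=1+4\beta .
\]
Then \eqref{eq:rec} gives $2x_5=-1+4q$, $x_6=-2+4r$ and $x_7=2v$, where
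\[
 q=\beta+\zeta-2\alpha+4\beta\zeta,\quad
 r=\zeta-3\alpha+6\beta(\zeta+q),\quad
 v=-r-2q+4qr-2\beta .
\]
Backwards, it gives $2x_1=-1+4q'$, $x_0=-2+4r'$ and $x_{-1}=2v'$, where
$q',r',v'$ are obtained by exchanging $\alpha$ and $\beta$. As polynomials,
$v\equiv\alpha+\zeta$ and $v'\equiv\beta+\zeta$ modulo $2$. So
$(\beta,\zeta)\mapsto(v,v')$ is a bijective isometry of $R^2$.

Take $(x_7,x_{11},x_{12},x_{14})\in(6,6,4,12)+16R^4$, and determine
$\beta,\zeta$ by $2v=x_7$ and $2v'=x_{14}$. Then
$\beta\equiv\zeta\equiv\alpha+1$, $q\equiv r'\equiv0$ and $q'\equiv r\equiv1$
modulo $2$. Define
\[
 x_8=x_6x_7-x_5,\quad x_{13}=x_{14}x_0-x_1,\quad
 x_{10}=x_{11}x_{12}-x_{13},\quad x_9=\frac{x_7+x_{10}}{x_8}.
\]
We find
\begin{equation}\label{eq:list}
 (x_0,2x_1,2x_5,x_6,2x_8,x_9,2x_{10},2x_{13})\equiv(6,3,7,2,1,7,3,5)\pmod 8 .
\end{equation}
It follows that
\[
 (x_7,x_{11},x_{12},x_{14})\longmapsto
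 \Big(\frac{x_6+x_9}{3x_8},\ \frac{x_9+x_{12}}{3x_{10}},\
 \frac{x_{11}+x_{14}}{x_{13}},\ \frac{x_{12}+x_0}{3x_{13}}\Big)
\]
maps $(6,6,4,12)+16R^4$ into itself. If the argument changes by a multiple of
$2^m$, then the left side of \eqref{eq:list} changes by a multiple of
$2^{m+1}$, and so does the image. This contraction has a fixed point. For it,
upon putting $x_{15}=x_0$ and $x_{16}=x_1$, the relation \eqref{eq:rec} holds
for $-1\le i\le13$, except perhaps for $i=8$. Since $x_{14}=x_{-1}$, the
invariance of $\Delta$ under the other steps gives
\[
 (x_8-x_{11})(x_8+x_{11}-x_9x_{10})=0 .
\]
As $x_8\ne x_{11}$, the relation also holds for $i=8$. So
$\ux(\alpha)=(x_1,x_2,x_3)$ is fixed by $G$ for every $\alpha\in\bZ_2$.

Modulo $8$, the formulas for $v$ and $v'$ now read
\[
 3\equiv-3\zeta-\alpha+2\beta^2,\qquad
 6\equiv-3\zeta-\beta+2\alpha^2+4\alpha .
\]
Since $2\beta^2\equiv2(\alpha+1)^2$, they give
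$\zeta\equiv5+\alpha+6\alpha^2$ and $\beta\equiv3+\alpha$. Expanding
$\Delta(\ux(\alpha))=\Delta(x_2,x_4,x_3)$, we get
$4\Delta(\ux(\alpha))=19+8\Theta$, where
\[
 \Theta\equiv\alpha+\beta-2\zeta+2\zeta^2
 +4(\alpha\beta+\alpha\zeta+\beta\zeta)\equiv-1+4\alpha+2\alpha^2\pmod 8 .
\]
Thus $\frac14\,d\Theta/d\alpha\equiv1+\alpha$ modulo $2$, and this series has a
root $\alpha_0\in\bZ_2$ by Hensel's lemma. The point $\ux=\ux(\alpha_0)$ has the
required absolute values.

The differential $dG$ at $\ux$ fixes the tangent vector to the curve. This
vector is non-zero, as $dx_2/d\alpha=4$, and lies in the kernel of $d\Delta$.
The differential also preserves the linear form $d\Delta$, which is non-zero
because $|6x_2-3x_1x_3|=4$. So $dG$ is triangular in some basis, with diagonal
$(1,\pm1,1)$. After rescaling the basis, it preserves the $\bZ_2$-lattice
$\Lambda$ that the basis spans. By Taylor's formula, $G$ maps
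$\ux+2^m\Lambda$ into itself for all large $m$.
\end{proof}

We take $\Omega$ so small that $|x_1|=2$, $|x_2|=1$ and $|\Delta|=4$ on it.
Each point of $\Omega$ is the triple of a pair of matrices over $\bQ_2$.
Indeed, $z^2-3x_1z+3$ has distinct roots in $\bQ_2$, so we can take $A_1$
diagonal. The other two traces then fix the diagonal of $A_2$, and we choose its
other entries so that $\det A_2=3$.

\begin{lemma}\label{lem:bounded}
If $\Omega$ is small enough, the sequence $(\hW_i)$ is $2$-adically bounded for
each pair $(A_1,A_2)$ with triple in $\Omega$.
\end{lemma}

\begin{proof}
The matrix $C=\hW_2^{-1}\hW_1^{-1}\hW_2\hW_1$ has eigenvalues $t,t^{-1}$, where
$|t|=4$ and $t$ depends continuously on the triple. In a basis where
$C=\mathrm{diag}(t,t^{-1})$, write $\hW_i=\smat{d_i}{b_i}{c_i}{d_i'}$. Put
$\Pi=(C-t^{-1}I)/(t-t^{-1})$ and $\Pi'=I-\Pi$. By Fricke's theorem, for each
fixed $j$, the numbers
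\begin{equation}\label{eq:cont}
\begin{gathered}
 d_j=\tr(\Pi\hW_j),\qquad d_j'=\tr(\Pi'\hW_j),\\
 b_jc_2=\tr(\Pi\hW_j\Pi'\hW_2),\qquad c_jb_2=\tr(\Pi'\hW_j\Pi\hW_2)
\end{gathered}
\end{equation}
are continuous functions of the triple. Shifting all indices by $15$ applies
$G$ to the triple. Since $15$ is odd, it also inverts $C$, and so it exchanges
$\Pi$ and $\Pi'$.

From $\tr(\hW_2C)=\tr\hW_2$ we get $d_2d_2'=3x_2^2/\Delta$, whence
$|b_2c_2|=1$. Thus $|b_ic_i|=1$ for all $i=15m+2$ with $m\ge0$. In particular
the function $b_{17}c_2$ does not vanish at $\ux$, and we may assume that its
absolute value is a constant $\rho>0$ on $\Omega$. For $i=15m+2$, this gives
$|b_{i+15}c_i|=\rho$ if $m$ is even and $|c_{i+15}b_i|=\rho$ if $m$ is odd. So
$|b_{i+15}/b_i|$ is alternately $\rho$ and $1/\rho$. Hence $|b_i|$ and $|c_i|$
are bounded above and below for these $i$. The functions \eqref{eq:cont} with
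$2\le j\le17$ are bounded on $\Omega$, and so all entries of all $\hW_j$ are
bounded.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:D}]
Let $\Gamma_0$ be the group of matrices in $\SL_2(\bZ[1/2])$ whose lower left
entry lies in $3\bZ[1/2]$. It is dense in $\SL_2(\bQ_2)$, since the latter is
generated by elementary matrices. It is normalized by $E=\smat0{-1}30$, and
$E^2=-3I$. Start from any pair over $\bQ_2$ with triple in $\Omega$, and
approximate it by $A_1,A_2\in E\Gamma_0$, still with triple in $\Omega$.

Let $M\in\SL_2(\bZ)$ have positive entries and be congruent to $I$ modulo
$3\cdot2^m$, with $m$ large. For all $n$, the matrices $M^nA_iM^n$ belong to
$E\Gamma_0$ and are $2$-adically close to $A_i$. Let $\lambda>1$ be the dominant
eigenvalue of $M$, and let $\Pi_M$ be the corresponding projector, which has
positive entries. Over $\bR$,
\[
 \lambda^{-2n}M^nA_iM^n\longrightarrow\tr(\Pi_MA_i)\,\Pi_M .
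\]
Here $\tr(\Pi_MA_i)\ne0$, since its trace from $\bQ(\lambda)$ to $\bQ$ is
$\tr A_i\ne0$. Replace $A_i$ by $M^nA_iM^n$ with $n$ large. Then, for some
$\epsilon\in(0,1)$ and $i=1,2$, all ratios of entries of $\hW_i$ are at least
$\epsilon$, and $\|\hW_i\|\ge2/\epsilon$. By \cite[Lemma 6.2]{Rb}, this implies
$\|\hW_{i+2}\|>\epsilon\|\hW_{i+1}\|\,\|\hW_i\|$ for all $i\ge1$. In particular
these real norms tend to infinity.

Let $(W_i)$ be the Fibonacci sequence in $\cP$ formed by positive multiples of
the $\hW_i$. Since $\hW_i\in\Gamma_0\cup3^{-1/2}E\Gamma_0$, the odd part of
$\det W_i$ is $1$ or $3$. Its $2$-part is bounded by Lemma \ref{lem:bounded}. So
$(W_i)$ is unbounded and satisfies \eqref{eq:conv}. We have
$\kappa\in\bZ[1/2]$ and $|\kappa|=4$. As $\kappa\ne\pm2$, the matrices
$W_1,W_2$ have no common eigenvector and $W_1W_2\ne\pm W_2W_1$. By
\cite[Lemma 4.4]{Rb}, the sequence is therefore admissible. So it is associated
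to an extremal number for which $\kappa$ has denominator $4$.

The values of $\kappa+2$ obtained in this way are dense in the infinite set
$\Delta(\Omega)$. They thus come from infinitely many orbits. The last assertion
follows from Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} shows that one can take $t=0$ in \eqref{eq:measure}
exactly when $\kappa\in\bZ$. Our proof of equidistribution gives no rate. So,
for $\kappa\notin\bZ$, it does not decide whether \eqref{eq:measure} also fails
for some $t>0$.
\end{remark}

\end{document}
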